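# Instantons, signatures and the Gromoll filtration in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use the Yang–Mills moduli space of a family of 4-spheres to study the homotopy spheres produced by diffeomorphisms of the 4-disc. No exotic $(4j-1)$-sphere which bounds a parallelizable manifold arises in this way. In particular, no exotic sphere of dimension 7 or 11 does. We also show that the Pontryagin–Weiss numbers of smooth $D^4$-bundles over spheres vanish.

## Introduction

How many exotic spheres are already visible in dimension four? A $k$-parameter family of diffeomorphisms of $D^d$, fixed near the boundary, can be read as one diffeomorphism of $D^{d+k}$ and used to glue two discs. This defines the *Gromoll map* [Gr]
$$\gamma_{d,k}\colon \pi_k\,\mathrm{Diff}_\partial(D^d)\longrightarrow \Theta_{n},\qquad n=d+k+1 .$$
Its images $\Gamma^n_{k+1}$ form the Gromoll filtration of the group of homotopy $n$-spheres.

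Cerf [Ce] proved that $\Gamma^n_2=\Theta_n$ for $n\ge7$, and the map vanishes for $d\le 3$ by the theorems of Smale and Hatcher [Ha]. Antonelli, Burghelea and Kahn [ABK] found many exotic spheres in the subgroup $bP_{4j}$ coming from discs of about half their dimension. Crowley, Schick and Steimle [CSS] showed that $\gamma_{6,k}$ is non-zero for infinitely many $k$, by producing spheres which bound no spin manifold.

The case $d=4$ has, to our knowledge, remained open even for $n=7$. There Weiss [We1] proved that $\Gamma^7_3\ne\Theta_7$, and $\Gamma^7_3$ is the one undetermined step of the filtration (see the table in [CSS]). The source of $\gamma_{4,k}$ is large for infinitely many $k$, by Watanabe's work [Wa]. Our main result is:

**Theorem A.** *Let $\Sigma^n$ lie in the image of $\gamma_{4,k}$.*

*(i) $\Sigma$ bounds a spin manifold.*

*(ii) If $n=4j-1$, then $\Sigma$ bounds a spin manifold whose signature and decomposable Pontryagin numbers are zero. If moreover $\Sigma\in bP_{4j}$, then $\Sigma$ is the standard sphere.*

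This completes the Gromoll filtration of the Milnor spheres.

**Theorem B.** *The maps $\pi_2\,\mathrm{Diff}_\partial(D^4)\to\Theta_7$ and $\pi_6\,\mathrm{Diff}_\partial(D^4)\to\Theta_{11}$ are zero. Thus $\mathbf Z/28=\Gamma^7_2\supset\Gamma^7_3=0$.*

**Remark.** We do not prove that $\gamma_{4,k}$ vanishes for every $k$. Apart from part (i) of Theorem A, the method says nothing about the cokernel of $J$ or the Kervaire spheres.

Weiss [We2] discovered that the Pontryagin classes of topological $\mathbb R^d$-bundles need not vanish above the usual range. They are algebraically independent already for $d=4$ [GRW2]. In high even dimensions they detect the first rational homotopy groups of $B\mathrm{Diff}_\partial(D^d)$ [KRW], through numbers recalled in Section 1.2. Smooth 4-discs behave differently.

**Theorem C.** *For every $j\ge2$, the Pontryagin–Weiss number $\mathrm{pw}\colon\pi_{4j-5}\,B\mathrm{Diff}_\partial(D^4)\to\mathbb Q$ is zero.*

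The proofs follow the scheme of Hambleton and Tanase [HT], which builds on [Do] and [HL]. They let a finite group act on the moduli space of charge one instantons, and use it as a cobordism from the 4-manifold to the links of the reducible connections. Orientations and $\mu$-classes decide which links can bound.

Here the diffeomorphism group takes the place of the finite group, and the moduli space $M$ bounds the total space of an $S^4$-bundle. There are no reducible $SU(2)$ instantons on $S^4$, so we enlarge the structure group to $SU(3)$. Then $M$ itself is the reducible stratum, and its link bounds. This forces certain characteristic numbers of $M$ to vanish, and an index computation identifies one of them with $\mathrm{pw}$.

**Acknowledgement.** Several other ideas are borrowed. Regarding one moduli space as the reducible locus of a larger one goes back to Pidstrigach and Tyurin [PT], and Zentner [Ze] proved a vanishing theorem in this way. Detecting Pontryagin classes by stabilization and the signature theorem is the method of [We2]. Instantons in families were applied to diffeomorphisms by Ruberman [Ru]; see the survey [Ko]. Baraglia [Ba] obtained relations among the primary characteristic classes of definite 4-manifold bundles from Seiberg–Witten theory.

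## 1 The model bundles

Cohomology has rational coefficients unless stated otherwise, and $B=S^m$ with $m\ge3$. Part (i) of Theorem A uses only Sections 1.1 and 2.1–2.3. Everywhere else $m=4j-5$, with $j\geq 2$.

### 1.1 Disc bundles and homotopy spheres

Fix a disc $D\subset S^4$ and two points $x_\pm$. Choose a metric which is flat on balls $2\Delta_\pm$ about $x_\pm$, disjoint from each other and from $D$. Let $\Delta_\pm$ be the concentric balls of half the radius.

An element $f\in\pi_{m-1}\mathrm{Diff}_\partial(D^4)$ clutches a disc bundle $E\to B$. Substituting $E$ for $D\times B$ in $S^4\times B$ gives a sphere bundle $\bar E$. We give it fibre metrics which are unchanged outside $D$. Up to orientation, the Gromoll sphere of $f$ is
$$\Sigma=E\cup (D^{m+1}\times S^3),$$
which is the result of surgery on the section $x_+\times B$ of $\bar E$.

By the Alexander trick, $E$ extends to a topological disc bundle over $D^{m+1}$. Its total space $\mathbf D$ is a disc with boundary $\Sigma$. In particular, $\bar E$ is homeomorphic over $B$ to $S^4\times B$.

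### 1.2 Framings

We consider framings $\varphi$ of the vertical tangent bundle $T_vE$ which are standard near the boundary of the fibres. The obstruction lies in the finite group $\pi_{m+3}SO(4)$, so $\varphi$ exists after replacing $f$ by a multiple.

Such a framing trivializes the vertical tangent microbundle of $\mathbf D$ along $\Sigma$. It therefore defines a topological $\mathbb R^4$-bundle $\zeta$ over $S^{4j}$, and we put
$$\mathrm{pw}(f)=\langle L_j(\zeta),[S^{4j}]\rangle .$$
This is a non-zero multiple of $p_j(\zeta)$. It is additive, and it is independent of $\varphi$ because $\pi_{m+4}SO(4)$ is finite. Hence it extends to a homomorphism defined for all $f$.

Together with the standard stable framing of $S^4$, the framing $\varphi$ gives a framing $\psi$ of $T_v\bar E\oplus\mathbb R$. Both this bundle and $\psi$ are pulled back along the collapse $\bar E\to S^4/D=S^4$.

### 1.3 Stable null-bordisms

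Let $W=\#_g(S^2\times S^2)$, and let $W_{g,1}$ be $W$ with an open disc removed. Frame $W_{g,1}$ as a boundary connected sum of $g$ copies of $W_{1,1}$, each with an admissible framing in the sense of [GRW1]. Let $\mathcal M_g$ be the corresponding component of the classifying space of vertically framed $W_{g,1}$-bundles, trivialized near the boundary. We use the following case of [GRW1, Theorem 1.5], which is valid in dimension four.

**Theorem 1.1** (Galatius–Randal-Williams). *The colimit $\mathcal M_\infty$ has the homology of a component of $\Omega^\infty\mathbb S^{-4}$. In particular it is rationally acyclic.*

Let $X=S^4\#W_-\#W_+$, where the copies $W_\pm$ of $W$ are attached at $x_\pm$, and let $Q_\pm=S^4\#W_\pm$. Join $D$ by a tube to a copy of $W_{g,1}$ in $W_\pm$, to obtain $\Omega_\pm\cong W_{g,1}$ disjoint from $2\Delta_\mp$. Choose $x_\infty\in W_+\setminus\Omega_+$. The standard framings of $D$ and of the two copies of $W_{g,1}$ extend to a framing of $X\setminus x_\infty$.

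Inserting $(E,\varphi)$ at $D$ gives framed $\Omega_\pm$-bundles over $B$. Take $g$ large and replace $f$ by a further multiple. By Theorem 1.1, these bundles extend over compact connected oriented manifolds $B_\pm$ with boundary $B$.

Completing the fibres trivially gives $Q_\pm$-bundles over $B_\pm$, and an $X$-bundle $\mathcal X$ over the closed manifold
$$\mathbf B=B_+\cup(-B_-).$$
It is framed away from the section $x_\infty$. Let $\omega\in H^{m+1}(\mathbf B)$ be the orientation class.

Over $B_\pm$, choose a maximal positive subbundle $P_\pm$ of the flat bundle $H^2(\Omega_\pm;\mathbb R)$, constant near $B$. Extend it as a trivial bundle over $B_\mp$.

For a connection $A$ on a vector bundle $V$, write $\mathcal D_A=d_A^*\oplus d_A^+$. For families pulled back from $\mathcal X$ or $\bar E$, the index theorem [AS] reads
$$\mathrm{ch}\,\mathrm{Ind}\,\mathcal D_V=-2\pi_*\mathrm{ch}(V)-(1+b^+)\,\mathrm{ch}(V|_{\rm section}).\tag{1.1}$$
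Indeed, the index density is $2+(1+b^+)U$, where $U$ is dual to the section $x_\infty$ or $x_+$. For $\mathcal X$ this follows from the framing. For $\bar E$ it follows because the even cohomology is spanned by $1$ and $U$.

**Lemma 1.2.** *We have $\mathrm{ch}(P_\pm\otimes\mathbb C)=g+s_\pm\omega$, where $s_++s_-=0$. If $s_-=0$ then $\mathrm{pw}(f)=0$.*

*Proof.* Formula (1.1) for the trivial bundle gives $\mathrm{ch}((P_-\oplus P_+)\otimes\mathbb C)=2g$. Over $B_-$ the bundle $P_+$ is trivial. So the reduced Chern character of $P_-$, which lies in $H^*(B_-,B)$, vanishes in $H^*(B_-)$. It therefore comes from $H^m(B)$ and has top degree. The same applies to $P_+$, and the first statement follows.

By the Alexander trick, the $Q_-$-bundle extends to a topological bundle $\hat Q$ over $B_-\cup D^{m+1}$. Its vertical tangent bundle is stably framed outside $\mathbf D$. The signature theorem then gives $\sigma(\hat Q)=\pm\mathrm{pw}(f)$.

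By Meyer's theorem [Me], $\sigma(\hat Q)$ is the signature of the base with coefficients in the flat bundle $H^2$. This is a linear function of $\mathrm{ch}(P_-)-\mathrm{ch}(P_-^\perp)$. If $s_-=0$, then both Chern characters equal $g$, since the sum of the two bundles is flat. Hence $\sigma(\hat Q)=0$. ∎

## 2 Moduli spaces in families

An *instanton* is an anti-self-dual connection with $c_2=1$ on a fibre of $\bar E$. We use two standard facts ([Do], [FU, §§8–9], [DK, §8.2]). Their constants are uniform over a compact family of metrics.

1. A sequence of $SU(2)$ or $SU(3)$ instantons has a subsequence which either converges, or concentrates at one point and converges to the product connection elsewhere.
2. Sufficiently concentrated $SU(2)$ instantons are regular, and the centre and scale define a diffeomorphism $p$ from this collar to $\bar E\times(0,\lambda_0)$.

### 2.1 A patching estimate

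The adjoint operator is $\mathcal D_A^*(\xi,u)=d_A\xi+d_A^*u$. Let $O$ be a finite dimensional space mapping linearly to self-dual forms. Let $|w|_O$ be the norm of the pairing of $w$ with $O$, normalized using the $L^{4/3}$ norm. We consider the scale invariant estimate
$$\|w\|_4\le C\big(\|\mathcal D_A^*w\|_2+|w|_O\big),\tag{2.1}$$
either for all $w=(\xi,u)$, or only for self-dual forms $w=(0,u)$.

If it holds for all $w$, we say that $O$ *stabilizes* $\mathcal D_A$. By duality, the equation $\mathcal D_Aa=\alpha$ can then be solved modulo $O$ with $\|a\|_2\le C\|\alpha\|_{4/3}$.

**Lemma 2.1.** *(i) Suppose that $\|F_A^+\|_2$ is small on a sufficiently small ball. Then (2.1) holds for self-dual forms supported in that ball, with $O=0$ and a universal constant.*

*(ii) Let the manifold be $U_1\cup U_2$, where the overlap contains a nearly Euclidean annulus $\rho\le r\le T\rho$. Suppose that (2.1) holds, with constant $C$ and spaces $O_i$, for sections compactly supported in $U_i$. If $T$ is large and each $O_i$ has small $L^{4/3}$ norm on the other open set, both in terms of $C$, then (2.1) holds globally. The space is $O_1\oplus O_2$, and the constant depends only on $C$.*

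*Proof.* The Weitzenböck formula on self-dual forms involves only $F_A^+$ and the curvature of the metric. So (i) follows from the Kato and Sobolev inequalities.

For (ii), take a logarithmic cut-off $\beta$ on the annulus, with $\|d\beta\|_4=O((\log T)^{-3/4})$. Apply the hypothesis to $\beta w$ and to $(1-\beta)w$. The error terms are small multiples of $\|w\|_4$ and can be absorbed. ∎

### 2.2 Reducible connections

The fibres are simply connected and have $H^2=0$. So a reducible $SU(3)$ instanton is the sum of an irreducible $SU(2)$ instanton and a trivial line. Its stabilizer in $G=PU(3)$ is conjugate to a fixed circle $S$.

**Lemma 2.2.** *A sufficiently concentrated $SU(3)$ instanton is reducible, and $H^+_A=0$ for both the standard and the adjoint bundle.*

*Proof.* Estimate (2.1) holds for self-dual forms with the product connection and $O=0$, since $b^+(S^4)=0$. By fact 1, it persists outside any small ball around the point of concentration. Lemma 2.1 then gives $H^+_A=0$.

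For the standard bundle, the index is $h^1-h^0-h^+=2-3=-1$. Hence $h^0\ge1$, and there is a parallel section. ∎

For concentrated $SU(2)$ instantons the same count shows that the operator $\mathcal D_{\mathbb E}$, twisted by the standard rank two bundle $\mathbb E$, is invertible.

### 2.3 General position

Let $\mathcal C\to B$ be the Hilbert manifold of $SU(3)$ connections framed at $x_+$, modulo gauge. The group $G$ acts on it, and $F^+$ is an equivariant Fredholm section.

By Lemma 2.2, the fibrewise linearization is onto outside a compact set of solutions. We can therefore choose a representation $\Lambda$ of $G$ and an equivariant bundle map $\iota$ from $\Lambda$ to self-dual forms which makes it onto at every solution. We take $\iota$ to vanish near the very concentrated instantons. Near the solutions, the set
$$\mathcal T=\{(A,l):F_A^++\iota_A(l)=0\}$$
is a finite dimensional $G$-manifold. The framed moduli space is the zero set of the projection $\ell\colon\mathcal T\to\Lambda$.

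The fibre of $\mathcal C$ has fundamental group $\pi_4SU(3)=0$. So the determinant line is trivial, and $\mathcal T$ is oriented. After shrinking $\mathcal T$, every stabilizer is finite or conjugate to $S$.

Let $\mathcal T_1$ be the stratum of circle type. Its orbit space $\mathcal T^S/SO(3)$ is a manifold, on which $\ell$ restricts to a section $\ell^0$ with values in $\Lambda^S$. Perturb $\ell^0$ slightly, on a compact set, to be transverse to zero. Truncate the zero set at a small scale $\lambda$ in the collar.

The result is a compact oriented manifold $M\to B$ of dimension $m+5$, with $\partial M=\bar E$. It parametrizes irreducible $SU(2)$ connections. (The perturbation may also add a small connection on the determinant line, which we deform linearly to zero.)

Stably $TM\cong\tau\oplus TB$, where $\tau=\mathrm{Ind}\,\mathcal D_{\mathrm{ad}}$. Along the boundary, $\tau$ is the kernel bundle, and $dp$ identifies it with $T_v\bar E\oplus\mathbb R$.

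**Lemma 2.3.** *The universal bundle over $M$ lifts to an $SU(2)$-bundle $\mathbb E$, and $M$ is spin.*

*Proof.* Both obstructions are pulled back from $H^2(-;\mathbf Z/2)$ of the fibrewise space of irreducible connections. Since $B$ is 2-connected, it is enough to treat a single fibre $S^4$.

The real Dirac operator twisted by a charge one bundle has odd index. So $-1\in SU(2)$ acts non-trivially on its determinant line. This line defines a lift of the base-point $SO(3)$-bundle, which therefore has $w_2=0$.

The operator $\mathcal D$ is the Dirac operator twisted by $S^+$. In $KSp(S^4)$, the bundle $S^+$ is the trivial line plus a generator supported at a point. Hence $\tau$ is a quaternionic class plus or minus the adjoint base-point bundle. Both have $w_2=0$. ∎

### 2.4 The link of the reducible stratum

Now let $m=4j-5$, so that $\dim M=4j$. Put $\nu=c_2(\mathbb E|_{x_+})\in H^4(M)$.

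A fibre of $\bar E$ bounds in $M$, so $\nu|_{\bar E}=0$. Also $H^3(M)\to H^3(\bar E)$ is onto, because the target is pulled back from $B$. Thus $\nu$ has a unique lift to $H^4(M,\partial M)$, and the number $\nu^j[M]$ is defined.

Since $\mathcal D_{\mathbb E}$ is invertible over $\partial M$, it has a relative index $I\in K(M,\partial M)$, of rank zero. We have $c_2(\mathbb E)=\nu+U$ and $U^2=0$. Formula (1.1) then shows that the Pontryagin classes of $M$, and the absolute Chern classes of $I$, are multiples of powers of $\nu$. Using $\mathrm{ch}(\mathbb E)=2-c_2+c_2^2/12-\cdots$, it also gives
$$c_2(I)=-\tfrac23\,\nu\quad\text{in }H^4(M).\tag{2.2}$$

**Proposition 2.4.** *We have $\nu^j[M]=0$ and $\langle\mathrm{ch}_{2j}(I),[M,\partial M]\rangle=0$.*

*Proof.* Remove a thin tubular neighbourhood of $\mathcal T_1$ from $\mathcal T$ and divide by $G$. This gives an oriented orbifold, whose boundary is the link of the reducible stratum. By Lemma 2.2 and fact 1, the zero set of $\ell$ in this orbifold is compact. So the Euler class $e(\Lambda,\ell)$ has compact support. By Stokes' theorem, its product with any class defined on the orbifold integrates to zero over the link.

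The universal adjoint bundle has rational characteristic classes $c_2$ and $c_3$. We use the classes
$$t=\pi_*c_3,\qquad \nu'=c_2|_{x_+}+\tfrac34t^2 .$$
On the link the universal bundle splits formally as $(\mathbb E\otimes L)\oplus L^{-2}$. Here $u=c_1(L)$ is a non-zero multiple of the generator $h\in H^2(BS)$. Then
$$c_2=c_2(\mathbb E)-3u^2,\qquad c_3=-2u\,(u^2+c_2(\mathbb E)).$$
It follows that $t=-2u$ and $\nu'=\nu$ on the link.

Let $\mathcal N$ be the normal bundle of $\mathcal T_1$, and write $\Lambda=\Lambda^S\oplus\Lambda^\perp$. On the link we can deform $\ell$ to the pair consisting of $\ell^0$ and the normal derivative $\mathcal N\to\Lambda^\perp$. The Euler class of $\ell^0$ cuts the base down to $M$.

At an instanton, the kernel and cokernel of the normal derivative are those of $\mathcal D_{\mathbb E}$, on which $S$ acts with weight one. So the normal derivative represents $I$, with weight one, in $K_S(M,\partial M)$. Therefore
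$$e_S(\Lambda^\perp)/e_S(\mathcal N)=1+\sum_{i\ge1}c_i(-I)\,h^{-i},$$
with relative Chern classes on the right.

Integration over the fibres of $S(\mathcal N)/S$ is given, up to sign, by dividing by $e_S(\mathcal N)$ and taking the residue in $h$ [Ka]. Apply this to $t^{2b-1}\nu'^{\,a}$, where $a+b=j$ and $b\ge1$. We obtain
$$\langle\nu^a\,c_{2b}(-I),[M,\partial M]\rangle=0 .$$

For $b=1$, equation (2.2) gives $\nu^j[M]=0$. Every decomposable Chern number of $I$ is a multiple of $\nu^j[M]$, and so vanishes. The case $b=j$ now gives the second assertion. ∎

We will need to replace $f$ by a multiple.

**Lemma 2.5.** *If $M_f$ and $M_{kf}$ are obtained from $f$ and $kf$, then $\sigma(M_{kf})=k\,\sigma(M_f)$.*

*Proof.* The bundles extend over $P=S^{m+1}\setminus(k+1\text{ discs})$. The construction of Section 2.3 over $P$ gives a null-bordism of $M_{kf}\cup\bar E_P\cup(-kM_f)$.

Now $\bar E_P\simeq P\times S^4$. Its middle cohomology is zero unless $j=2$, and in that case it injects into the cohomology of the boundary. So $\sigma(\bar E_P)=0$, and Novikov additivity applies. ∎

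## 3 The structure of the index bundles

We next construct explicit connections for which the stabilized kernels are known. Throughout, $V$ is $\mathbb E$ or $\mathrm{ad}\,\mathbb E$.

### 3.1 Small summands

Give the complement of a point in $W$ a metric which is Euclidean outside a compact set. Scaling it by $\varepsilon$ and inserting it in a flat ball defines a connected sum $Q\#_\varepsilon W$.

Represent a maximal positive subspace of $H^2(W)$ by closed forms supported in $W_{g,1}$, and let $O_W$ be the space of their self-dual parts. The pairing of $O_W$ with closed self-dual forms is the cup product.

The product connection on the punctured manifold satisfies (2.1), with $O=O_W$, for compactly supported sections. For $\xi$ this is the Sobolev inequality. For $u$, the Weitzenböck formula and Rellich's lemma reduce it to showing that a closed self-dual form in $L^4$, orthogonal to $O_W$, is zero.

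Such a form has harmonic coefficients on the end. Its leading term $r^{-2}\cdot(\text{constant})$ is closed only if it vanishes, so the form lies in $L^2$. It then extends to a harmonic self-dual form on $W$. That form is zero, because it pairs trivially with a maximal positive subspace.

**Lemma 3.1.** *Consider a family of connections $A$ on closed manifolds $Q$, stabilized by spaces $O$ with a uniform constant. Suppose that the metrics are flat, and the connections and the forms in $O$ are uniformly smooth, on a fixed ball about $x$. Let $q\colon Q\#_\varepsilon W\to Q$ collapse the summand and a ball of radius $r$ to $x$.*

*For $r$ small and $\varepsilon\ll r$, the space $O\oplus(O_W\otimes V_x)$ stabilizes $\mathcal D_{q^*A}$. Cutting off and projecting gives an isomorphism between the stabilized kernels, arbitrarily close to an isometry.*

*Proof.* In a radial gauge at $x$, pulling back by $q$ changes $A$ by a form which is small in $L^4$. So Lemma 2.1(ii) gives (2.1), uniformly in $\varepsilon$.

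Kernel elements are uniformly bounded near $x$. Cutting them off produces an error which tends to zero in $L^{4/3}$, and this is removed by a correction which is small in $L^2$. The resulting map of kernels is almost isometric. The ranks agree by the index formula. ∎

Represent $P_\pm$ by a family of closed forms supported in $\Omega_\pm$, equal near $B$ to the fixed forms in $W_\pm$. Let $O_\pm\cong P_\pm$ be the bundle of their self-dual parts.

Choose fibre metrics over $B_\pm$ which are standard outside $\Omega_\pm$, and in which $W_\pm$ has a fixed small size over $B$. Then add a collar to $B_\pm$ along which $W_\pm$ shrinks to size $\varepsilon$. The other summand has size $\varepsilon$ throughout.

By compactness away from the collars, and by Lemma 2.1(ii), there is a constant $C_0$ **independent of $\varepsilon$** with the following properties on all fibres $Q_\pm$ and $X$:

- the product connection satisfies (2.1) for self-dual forms, with $O_\pm$ and $O_-\oplus O_+$ respectively;
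- functions satisfy $\|\phi-\bar\phi\|_4\le C_0\|d\phi\|_2$, where $\bar\phi$ is the mean value.

The same holds on the fibres of $\bar E$, with $O=0$.

### 3.2 Model instantons

The standard instanton $A_0$ on $\mathbb R^4$ is $\mathrm{Spin}(4)$-equivariant, with fibre $S^+$ at infinity. In a gauge regular at infinity, its connection form is $O(r^{-3})$ and its curvature $F_0$ is $O(r^{-4})$.

Cut it off between the radii $R$ and $2R$, scale by $\lambda$, and transplant it to a point $z$ by the exponential map. Extend it by the product connection with fibre $S^+_z$. We call the result the *model* $A=A_{z,\lambda}$.

For $\lambda$ small, $F_A^+$ is supported in $B(z,2R\lambda)$, and
$$\|F_A^+\|_2=O(R^{-2}),\qquad\|F_A^+\|_{4/3}=O(\lambda/R).$$
We twist $O$ by the product bundle outside this ball, and extend by zero inside it.

An element $v\in T_z\oplus\mathbb R$ defines a translation plus a dilation of $\mathbb R^4$. The form $\iota_vF_0$ lies in $\ker\mathcal D_{A_0}$. Cut it off between $R/2$ and $R$, and transplant it, to get a form $e_v$. Its $L^2$ norm is comparable to $\lambda|v|$, and
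$$\|d_A^+e_v\|_{4/3}=O(\lambda|v|/R),\qquad \|d_A^*e_v\|_{4/3}=O(\lambda|v|/R^2).\tag{3.1}$$
The second bound uses the fact that a radial cut-off leaves the dilation mode co-closed.

**Lemma 3.2.** *Let $R$ be large in terms of $C_0$. Let $\lambda$ be small in terms of $R$ and of the metric and the forms in $O$ near $z$. Then $O$ stabilizes $\mathcal D_A$, with a constant depending only on $C_0$ and $\lambda$.*

*For $V=\mathbb E$ the stabilized operator is invertible. For $V=\mathrm{ad}\,\mathbb E$, projecting the forms $e_v$ identifies its kernel with $T_z\oplus\mathbb R$, with relative error $O(1/R)$.*

*Proof.* Lemma 2.1 gives (2.1) for self-dual forms, with a constant depending only on $C_0$.

Since $A_0$ has no parallel section on the unit ball, $\|\xi\|_{L^4(B(z,\lambda))}\le C\|d_A\xi\|_2$. Applying the scalar Sobolev inequality to $|\xi|$ gives
$$\|\xi\|_{L^4(B(z,2R\lambda))}\le CR\,\|d_A\xi\|_2 .$$
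Globally it gives $|\xi|=c+\phi$, with $c$ constant and
$$\lambda|c|+\|\phi\|_4\le C\|d_A\xi\|_2.\tag{3.2}$$

The cross term in $\|d_A\xi+d_A^*u\|_2^2$ is $2\langle F_A^+\xi,u\rangle$. It is at most $CR^{-1}\|d_A\xi\|_2\|u\|_4$. Therefore
$$\|d_A\xi\|_2+\|u\|_4\le C_1\big(\|\mathcal D_A^*(\xi,u)\|_2+|u|_O\big),\tag{3.3}$$
where $C_1$ depends only on $C_0$. Together with (3.2), this proves that $O$ stabilizes $\mathcal D_A$.

By the index formula, the stabilized kernels have dimensions $0$ and $5$. The kernel is the orthogonal complement of the forms $\mathcal D_A^*(\xi,u)$ with $|u|_O=0$. By (3.1) and (3.3), $e_v$ is orthogonal to these up to a relative error $O(1/R)$. ∎

### 3.3 The boundary of $M$

**Lemma 3.3.** *For $R$ large and $\lambda$ small, the family of instantons over $\partial M=\bar E$ is homotopic to the family of models $A_{z,\lambda}$. Along the homotopy, $\mathcal D_{\mathbb E}$ is invertible and $\mathcal D_{\mathrm{ad}}$ is onto. The identifications of $\ker\mathcal D_{\mathrm{ad}}$ with $T_v\bar E\oplus\mathbb R$ given by $dp$ and by Lemma 3.2 agree up to homotopy and fixed signs on the two summands.*

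*Proof.* We use Taubes' construction [Ta], with the norms
$$\|a\|_\lambda=\|a\|_4+\lambda^{-1}\|a\|_2,\qquad\|\alpha\|'_\lambda=\|\alpha\|_2+\lambda^{-1}\|\alpha\|_{4/3}.$$
Let $\Psi=d_A^*(d_A^+d_A^*)^{-1}$ be the right inverse of $d_A^+$ at the model. By (2.1), $\|\Psi\alpha\|_2\le C\|\alpha\|_{4/3}$. The Weitzenböck formula on 1-forms, with $|F_A|\le C\lambda^{-2}$, then gives
$$\|\Psi\alpha\|_\lambda+\|\nabla_A\Psi\alpha\|_2\le C\|\alpha\|'_\lambda .$$
Also $\|a\wedge b\|'_\lambda\le C\|a\|_\lambda\|b\|_\lambda$ and $\|F_A^+\|'_\lambda=O(1/R)$.

The contraction principle gives a continuous family of instantons $A+a$, with $\|a\|_\lambda+\|\nabla_A a\|_2=O(1/R)$. Their centres and scales are close to $(z,\lambda)$. So this family is homotopic to $\partial M$ inside the collar.

By (3.2), $\|a\xi\|_2+\|au\|_2\le C\|a\|_\lambda(\|d_A\xi\|_2+\|u\|_4)$. Hence (3.3), and the conclusions of Lemma 3.2, hold all along the segment from $A$ to $A+a$.

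Finally, $p$ is defined by integrating $|F|^2$ against cut-off functions at scale $\lambda$. Its derivative is therefore continuous in the rescaled $L^2$ norm. The variation $\iota_vF_0$ moves the centre and scale by the flow of $v$, and the last assertion follows. ∎

We attach this homotopy to $M$ as an outer collar. From now on the connections over $\partial M$ are the models.

## 4 A closed cycle and the proofs of the theorems

Assume that $f$ has been replaced by a multiple, as in Section 1.3. We close up $M$ by letting the model instanton travel through the null-bordisms $B_\pm$. The parameters are chosen in the order $R$, $\lambda$, $r$, $\varepsilon$. This is possible because $C_0$ does not depend on $\varepsilon$.

### 4.1 The cycle

Let $N_1$ be the total space of the $Q_-$-bundle over $B_-$. Let $N_2=W'\times B_+$, where
$$W'=(\Delta_-\#W_-)\cup_\partial(-\Delta_-).$$
The three boundaries are
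$$\begin{aligned}\partial M&=(\bar E\setminus\Delta_-)\cup(\Delta_-\times B),\\ \partial N_1&=(\bar E\setminus\Delta_-)\cup((\Delta_-\#W_-)\times B),\\ \partial N_2&=((\Delta_-\#W_-)\times B)\cup(-\Delta_-\times B).\end{aligned}$$
Put $Z=(-N_1)\cup N_2$. Then $N=M\cup_{\bar E}Z$ is a closed oriented $4j$-manifold, with a map to $\mathbf B$.

We define a family of connections on the pull-back of $\mathcal X$ to $N$.

- Over $M$, pull back the given connections by collapsing $W_-$ and $W_+$.
- At $(z,b)\in\Delta_+\times B_-\subset N_1$, take the model $A_{z,\lambda}$ on the fibre $Q_-$, and pull it back by collapsing $W_+$.
- At $(z,b)\in(-\Delta_-)\times B_+\subset N_2$, take the model $A_{z,\lambda}$ on the fibre $Q_+$, and pull it back by collapsing $W_-$.
- Every other point of $Z$ is a point $z$ of a fibre $X$. Take the model centred there.

In the last region the scale is $\lambda$ along the boundary with the other three, and it decreases rapidly to a value small enough for Lemma 3.2. Near that boundary $z$ is at a definite distance from the summands, so Lemma 3.2 applies at all scales up to $\lambda$. The definitions agree on the overlaps.

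Let $\eta\to Z$ be the bundle of tangent spaces at the centres $z$. The framing trivializes it outside the two regions $\Delta_\pm\times B_\mp$, and on these regions it is independent of $b$. So $\eta$ is pulled back along a collapse
$$\rho\colon Z\to Y=(\Delta_+/\partial)\vee(\Delta_-/\partial).$$
The restriction of $\rho$ to $\bar E$ factors through the collapse $\bar E\to S^4$ of Section 1.2. We regard $\rho$ as a map of pairs $(Z,\bar E)\to(Y,S^4)$, replacing $Y$ by a 5-dimensional mapping cylinder.

There are two *background* bundles over $N$. The first, $\mathbb E_+$, is the restriction of $\mathbb E$ to $x_\infty$. The second, $\mathbb E_-$, is the fibre at $x_-$ over $M$ and over $(-\Delta_-)\times B_+$, and is $S^+(\eta)$ elsewhere. Put $\nu_\pm=c_2(\mathbb E_\pm)$. Both classes restrict to $\nu$ on $M$.

The forms in $O_\pm$ are twisted by $\mathbb E_\pm$. So Lemmas 3.1–3.3 give the following identities over $N$:
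$$\mathrm{Ind}\,\mathcal D_{\mathbb E}+P_-\otimes\mathbb E_-+P_+\otimes\mathbb E_+=I,\tag{4.1}$$
$$\mathrm{Ind}\,\mathcal D_{\mathrm{ad}}+P_-\otimes\mathrm{ad}\,\mathbb E_-+P_+\otimes\mathrm{ad}\,\mathbb E_+=\kappa.\tag{4.2}$$
Here $I$ is extended by zero over $Z$. The class $\kappa$ equals $\tau$ on $M$ and $\eta\oplus\mathbb R$ on $Z$, glued by the collar identification.

### 4.2 Characteristic numbers

Call a class in $H^4(N)$ *elementary* if it restricts to a multiple of $\nu$ on $M$, and to a class pulled back from $Y$ on $Z$. The classes $\nu_\pm$ are elementary.

**Lemma 4.1.** *Any product of $j$ elementary classes vanishes on $[N]$.*

*Proof.* An elementary class $x$ vanishes on $\bar E$. Since $H^4(S^4)\to H^4(\bar E)$ is injective, its restriction to $Z$ is pulled back from a class $y\in H^4(Y,S^4)$.

The map $H^3(M)\to H^3(\bar E)$ is onto, so a class in $H^4(N)$ is determined by its restrictions to $M$ and $Z$. Hence $x=a\nu+\rho^*y$, with both relative classes extended by zero.

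In a product of such sums, the mixed terms vanish because the supports are disjoint. Products of the classes $\rho^*y$ vanish for dimensional reasons. What remains is a multiple of $\nu^j[M]$, which is zero by Proposition 2.4. ∎

**Lemma 4.2.** *The Chern characters of $\mathrm{Ind}\,\mathcal D_{\mathbb E}$ and $\mathrm{Ind}\,\mathcal D_{\mathrm{ad}}$ are polynomials in elementary classes.*

*Proof.* Over $M$, the bundle $\mathbb E$ is pulled back by the collapse from $X$ to the fibre of $\bar E$. Over $Z$ it is pulled back by a fibrewise degree one collapse to the sphere bundle $S(\eta\oplus\mathbb R)$. Over $\partial M$, the second collapse factors through the first by a fibre homotopy equivalence.

Gluing gives an $S^4$-fibration over $N$, with a section which is the image of $x_\infty$. It receives a fibrewise degree one map from our family, and carries a class $c$ which pulls back to $c_2(\mathbb E)$.

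The class $\tilde c=c-\nu_+$ vanishes on the section and generates the cohomology of the fibre. So $\tilde c^{\,2}=\theta\tilde c$ for some $\theta\in H^4(N)$. Over $M$ we have $\tilde c=U$, so $\theta=0$. Over $Z$ the fibration, its section and $c$ are all pulled back from $Y$. Thus $\theta$ is elementary.

Every $\pi_*(c^n)$ is a polynomial in $\nu_+$ and $\theta$, and the lemma follows from (1.1). ∎

**Theorem 4.3.** *For every $f\in\pi_{4j-6}\mathrm{Diff}_\partial(D^4)$, we have $\mathrm{pw}(f)=0$ and $\sigma(M)=0$.*

*Proof.* By additivity and Lemma 2.5, we may replace $f$ by a multiple and use the cycle $N$.

Evaluate the Chern character of (4.1) on $[N]$. The right side gives zero by Proposition 2.4. The index contributes zero by Lemmas 4.1 and 4.2. By Lemma 1.2, the remaining terms give
$$0=\langle\omega\,(s_-\nu_-+s_+\nu_+),[N]\rangle=s_-\,\langle\omega\,(\nu_--\nu_+),[N]\rangle .$$

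The last factor can be computed on the fibre $W'$ of $N\to\mathbf B$ over a point of $B_+$. On this fibre $\mathbb E_+=S^+(\eta)$. The bundle $\mathbb E_-$ differs from it only over $-\Delta_-$, where the centre of the instanton passes once across $x_-$. So $\langle\nu_--\nu_+,[W']\rangle=\pm1$. Hence $s_-=s_+=0$, and Lemma 1.2 gives $\mathrm{pw}(f)=0$.

Now (4.2), with Lemmas 4.1 and 4.2, gives $\langle\mathrm{ch}_{2j}(\kappa\otimes\mathbb C),[N]\rangle=0$.

The framing $\psi$ splits the reduced class of $\kappa$ into two relative classes, one on $(M,\partial M)$ and one on $(Z,\bar E)$. The second is pulled back from $(Y,S^4)$, and so has no Chern character in degree $4j$. The first is the stable tangent bundle of $M$ relative to $\psi$, since $B$ is stably framed. Its decomposable Pontryagin numbers are multiples of $\nu^j[M]=0$. Therefore $p_j(M,\psi)[M]=0$ as well, and $L_j(M,\psi)[M]=0$.

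Finally, glue $M$ to the topological $S^4$-bundle over $D^{m+1}$ which extends $\bar E$. That piece has signature zero, and $\psi$ extends over the complement of $\mathbf D$ in it. The signature theorem for the resulting closed topological manifold gives
$$\sigma(M)=L_j(M,\psi)[M]\pm\mathrm{pw}(f)=0 .\qquad∎$$

*The proof of Theorem A.* Let $m=k+1$. Since $\Theta_5=\Theta_6=0$, we may assume that $m\ge3$. Attach a handle $D^{m+1}\times D^4$ to $M$ along the section $x_+\times B$. The result $\hat M$ has boundary $\Sigma$, and it is spin by Lemma 2.3. This proves (i).

Let $m=4j-5$. The attaching sphere has infinite order in $H_m(M)$, because it maps onto $B$ with degree one. So the handle changes the rational homology only in the odd degree $m$. It follows that $\sigma(\hat M)=\sigma(M)$, and that the decomposable Pontryagin numbers of $\hat M$ are multiples of $\nu^j[M]$. All these vanish, by Theorem 4.3 and Proposition 2.4.

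Brumfiel [Br] proved that every homotopy $(4j-1)$-sphere bounds a spin manifold with vanishing decomposable Pontryagin numbers. He also proved that one eighth of its signature, modulo $|bP_{4j}|$, depends only on the sphere and defines a retraction $\Theta_{4j-1}\to bP_{4j}$. The manifold $\hat M$ shows that this retraction sends $\Sigma$ to zero. If $\Sigma\in bP_{4j}$, then $\Sigma$ is therefore standard. ∎

*The proof of Theorem B.* We have $\Theta_7=bP_8$ and $\Theta_{11}=bP_{12}$ by [KM], so Theorem A applies. The equality $\Gamma^7_2=\Theta_7$ is Cerf's theorem. ∎

*The proof of Theorem C.* This is the first assertion of Theorem 4.3. ∎
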